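\documentclass[reqno]{amsart}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\cHZ}{c_{\mathrm{HZ}}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lie}{Lie}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
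\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Approximate abelianization and symplectic capacities]{Approximate abelianization and the symplectic capacities of coadjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53D20 (primary); 53D45, 14M15, 37J46 (secondary)}
\keywords{abelianization, coadjoint orbit, Hofer--Zehnder capacity, quantum Schubert calculus}

\begin{document}

\begin{abstract}
Gelfand--Cetlin data equip a coadjoint orbit with an action of a large torus, but only on an open dense subset. Such actions have been used to compute Gromov widths. They do not directly control the Hofer--Zehnder capacity, which depends on the dynamics at every point. We develop an approximate form of abelianization that holds uniformly on the whole of a projective manifold.

We use it to determine the Hofer--Zehnder capacity of every coadjoint orbit of every compact connected Lie group. The capacity of the orbit through a dominant element $\lambda$ is the sum of the numbers $\langle\lambda,\beta^\vee\rangle$ over the roots $\beta$ of Kostant's cascade. More generally, we prove that the relative Hofer--Zehnder capacity of any two disjoint opposite Schubert varieties is the least symplectic area of a degree that occurs in the quantum product of their classes. The classical upper bounds coming from Gromov--Witten invariants are therefore sharp on all flag manifolds. We also give a short proof of the Karshon--Tolman formula for the Gromov width that covers all orbits.
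\end{abstract}
\maketitle

\section{Introduction}

\subsection{Broad context}
Let $(M,\omega)$ be a closed connected symplectic manifold. Two basic measures of its size are the \emph{Gromov width} $w(M)$ and the \emph{Hofer--Zehnder capacity} $\cHZ(M)$ \cite{HZ}. The first is the supremum of the capacities of balls that embed symplectically into $M$. The second is the threshold for the oscillation $\max H-\min H$ above which a Hamiltonian $H$, constant near a minimum and near a maximum, must have a non-constant periodic orbit of period at most one. Holomorphic spheres give upper bounds on both quantities. For $\cHZ$, this goes back to Hofer--Viterbo \cite{HV}, with generalizations by Liu--Tian \cite{LT} and Lu \cite{Lu}.

A lower bound on $\cHZ(M)$ requires a Hamiltonian with large oscillation and no short periodic orbits anywhere on $M$. The standard source is the moment map of a Hamiltonian circle action \cite{HS}. Circle actions are scarce, and exact values of $\cHZ$ are correspondingly rare.

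\subsection{Abelianization and coadjoint orbits}
Let $G$ be a compact connected Lie group. Its coadjoint orbits $\Orb_\lambda$ carry more abelian symmetry than the maximal torus of $G$ suggests. The Gelfand--Cetlin systems of Guillemin--Sternberg \cite{GS} make an open dense subset of each unitary orbit toric, and Hoffman--Lane \cite{HL} extend this to all Lie types. Crooks--Weitsman \cite{CW} use these torus actions to abelianize symplectic quotients. Crooks--Pound \cite{CP}, whose work is our starting point, do so on every orbit-type stratum.

A principal application of these torus actions is to the Gromov width. Karshon--Tolman \cite{KT} and Lu \cite{Lu} computed it for Grassmannians, and the Karshon--Tolman conjecture predicts its value on every $\Orb_\lambda$. Caviedes Castro \cite{CC1} proved the predicted upper bound. Matching lower bounds come from Gelfand--Cetlin systems and their relatives for unitary and orthogonal groups \cite{Pab}, for rational orbits \cite{FLP}, and for regular orbits \cite{AHLL}. The remaining orbits are discussed as an open case in \cite{HL}.

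Less is known about the Hofer--Zehnder capacity. Grassmannians and Hermitian symmetric spaces are treated in \cite{Lu,LMZ,HS}. The closest work to ours is that of Caviedes Castro \cite{CC2}. He bounds $\cHZ(\Orb_\lambda)$ from above by the areas of paths in the Bruhat graph, and from below by means of circle subgroups of $G$. These bounds agree for $\operatorname{U}(n)$ and in some further cases. They differ for the regular orbits of most orthogonal groups and of the exceptional groups.

\subsection{Subtleties involved in computing the capacity}
Circle subgroups of $G$ cannot close this gap; see Example \ref{ex:og}. One might instead try a component of a Gelfand--Cetlin map. Such a function is only continuous along the complement of the toric locus. A ball can be embedded away from that complement, but a smoothing of the function may acquire short periodic orbits there. One also needs the circle to act without non-trivial finite stabilizers, since a stabilizer of order $m$ produces orbits of period $1/m$.

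We address the first issue by exchanging an exact torus action on a dense subset for an approximate one on the whole manifold. We address the second by degenerating the orbit into a chain of projective spaces, on which a natural circle has no non-trivial finite stabilizers.

\subsection{Summary of results}
Fix a maximal torus and a system of positive roots, and let $\lambda$ be dominant. We normalize the symplectic form $\omega_\lambda$ on $\Orb_\lambda$ so that the root sphere through $\lambda$ in the direction of a root $\alpha$ has area $|\langle\lambda,\alpha^\vee\rangle|$. Write $\mathcal B$ for Kostant's cascade of orthogonal roots; see Section \ref{sec:schubert}.

For disjoint closed subsets $A,A'\subset M$, let $\cHZ(M;A,A')$ be the supremum of those $h$ for which there is a Hamiltonian $H:M\longrightarrow[0,h]$ that equals $0$ near $A$, equals $h$ near $A'$, and has no non-constant periodic orbit of period at most one. The orbit $\Orb_\lambda$ is a flag manifold, with Schubert varieties $X_u$ and opposite Schubert varieties $X^v$ indexed by elements of the Weyl group.

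\begin{theorem*}
Let $G$ be a compact connected Lie group, and let $\Orb_\lambda$ be any coadjoint orbit of positive dimension.
\begin{enumerate}
\item[\textup{(i)}] The Hofer--Zehnder capacity of $\Orb_\lambda$ is
\[
\cHZ(\Orb_\lambda)=\sum_{\beta\in\mathcal B}\langle\lambda,\beta^\vee\rangle .
\]
\item[\textup{(ii)}] If $X_u\cap X^v=\emptyset$, then
\[
\cHZ(\Orb_\lambda;X_u,X^v)=\min\bigl\{\omega_\lambda(d)\mid q^d\text{ occurs in the quantum product }[X_u]\ast[X^v]\bigr\}.
\]
\item[\textup{(iii)}] The Gromov width of $\Orb_\lambda$ is the smallest positive number of the form $\langle\lambda,\alpha^\vee\rangle$, where $\alpha$ is a root.
\end{enumerate}
\end{theorem*}

No regularity or rationality is assumed of $\lambda$, and the proofs are independent of Lie type. Our main contribution is the lower bound in (ii), of which (i) is a consequence. Part (ii) gives a dynamical meaning to the minimal degrees of quantum Schubert calculus studied in \cite{FW,Pos,BCLM}. Part (iii) is the Karshon--Tolman conjecture. Its lower bound is a short deduction from a criterion of McDuff--Polterovich \cite{MP}, and we include it to complete the picture.

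The proof of (ii) has three steps. Theorem \ref{thm:abel} shows that a submanifold of a projective variety with a torus action can be moved symplectically until the torus is almost tangent to it at every point. Theorem \ref{thm:criterion} converts this into a lower bound on the capacity of an arbitrary projective manifold, given a grading of its ambient space that satisfies an inequality of {\L}ojasiewicz type. In Section \ref{sec:capacity} we obtain such gradings from Demazure modules, and show that their lengths are the degrees of a rational curve joining $X_u$ to $X^v$.

Several ingredients have precedents. Limits of conormal varieties are classical \cite{Kle}, and the {\L}ojasiewicz inequality is used by Harada--Kaveh \cite{HK} to control toric degenerations. Differentiating sections to lower their multiplicities is a technique of Ein--K\"uchle--Lazarsfeld \cite{EKL}. For a point $X_u$, our gradings come from the PBW filtration, whose degrees are studied in \cite{BBDF,CF}. The passage from formal arcs to rational curves in Proposition \ref{prop:curve} is familiar from the theory of semi-infinite flags \cite{FM}.

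\section{Preliminaries and conventions}
This section fixes notation and states the results that we quote. Section \ref{sec:orbits} concerns projective embeddings of coadjoint orbits. Section \ref{sec:schubert} covers Schubert varieties and the cascade. The upper bounds on capacities appear in Section \ref{sec:upper}.

\subsection{Coadjoint orbits as projective manifolds}\label{sec:orbits}
Let $V$ be a finite-dimensional Hermitian vector space, with inner product $(-,-)$ linear in the first argument. We normalize the Fubini--Study form $\FS$ on $\PP(V)$ so that lines have area one, and we take the circle to be $\R/\Z$. Given an orthogonal decomposition $V=V_0\oplus\cdots\oplus V_\delta$, write $y=y_0+\cdots+y_\delta$ for the decomposition of $y\in V$. With a suitable sign convention, the function
\begin{equation}\label{eq:moment}
[y]\longmapsto\frac{1}{|y|^2}\sum_{j=0}^{\delta}j\,|y_j|^2
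\end{equation}
generates the circle action with weight $j$ on $V_j$.

Coadjoint orbits are unaffected by central factors and finite covers, so we assume that $G$ is semisimple and simply connected. Let $G_\C$ be its complexification, with Lie algebra $\g_\C$. Choose opposite Borel subgroups $B$ and $B^-$ whose intersection $T_\C$ complexifies a maximal torus of $G$. Write $N$ and $N^-$ for their unipotent radicals, $W$ for the Weyl group, and $w_0\in W$ for the longest element. We use the same symbol for an element of $W$ and a lift of it to $G$. For each fundamental weight $\varpi_i$, let $V^{(i)}$ be the irreducible representation of highest weight $\varpi_i$. Equip it with a $G$-invariant inner product, and let $e_i$ be a unit highest weight vector.

Write a non-zero dominant element as
\[
\lambda=\sum_{i\in I}a_i\varpi_i,\qquad a_i>0\ \text{ for all }i\in I.
\]
The orbit $\Orb_\lambda$ is the flag manifold $G_\C/P$, where $P$ is the common stabilizer of the lines $[e_i]$ for $i\in I$. The maps $\iota_i:gP\longmapsto[ge_i]$ give a closed embedding of $\Orb_\lambda$ into $\prod_{i\in I}\PP(V^{(i)})$, and
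\begin{equation}\label{eq:kks}
\omega_\lambda=\sum_{i\in I}a_i\,\iota_i^*\FS .
\end{equation}

\subsection{Schubert varieties and the cascade}\label{sec:schubert}
For $u,v\in W$, set $X_u\coloneqq\overline{BuP/P}$ and $X^v\coloneqq\overline{B^-vP/P}$. The degree of a curve in $\Orb_\lambda$ is the tuple $d=(d_i)_{i\in I}$ of its degrees under the maps $\iota_i$. Its area is $\omega_\lambda(d)=\sum_{i\in I} a_id_i$. We say that $q^d$ \emph{occurs} in $[X_u]\ast[X^v]$ if some three-point, genus-zero Gromov--Witten invariant of degree $d$ with insertions $[X_u]$ and $[X^v]$ is non-zero. Put
\[
m_\lambda(u,v)\coloneqq\min\{\omega_\lambda(d)\mid q^d\text{ occurs in }[X_u]\ast[X^v]\}.
\]
We use the following part of \cite[Theorem 9.1]{FW}.

\begin{theorem}[Fulton--Woodward]\label{thm:FW}
Suppose that there is a morphism $\PP^1\longrightarrow\Orb_\lambda$ of degree $d$ whose image meets both $X_u$ and $X^v$. Then $q^{d'}$ occurs in $[X_u]\ast[X^v]$ for some degree $d'$ with $d'_i\leq d_i$ for all $i\in I$. In particular, $m_\lambda(u,v)\leq\omega_\lambda(d)$.
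\end{theorem}

The \emph{cascade} $\mathcal B$ is defined recursively. One takes the highest root of each irreducible component of the root system, and repeats the procedure in the subsystem orthogonal to these roots. Let $\g_\beta\subset\g_\C$ denote the root space of $\beta$, and put $\mathfrak b^-\coloneqq\Lie(B^-)$.

\begin{theorem}[Joseph \cite{Jos}, Kostant \cite{Kos}]\label{thm:cascade}
The roots in $\mathcal B$ are pairwise orthogonal, and $w_0$ is the product of their reflections. The group $B^-$ has an open orbit in $\g_\C/\mathfrak b^-\cong\Lie(N^-)^*$, and this orbit meets the image of $\bigoplus_{\beta\in\mathcal B}\g_\beta$.
\end{theorem}

\subsection{Capacities and their upper bounds}\label{sec:upper}
Let $(M,\omega)$ be a closed connected symplectic manifold. Call a smooth function on $M$ \emph{slow} if every non-constant periodic orbit of its Hamiltonian flow has period greater than one.

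\begin{definition}\label{def:capacity}
Let $A,A'\subset M$ be disjoint closed subsets. The \emph{relative Hofer--Zehnder capacity} $\cHZ(M;A,A')$ is the supremum of those $h>0$ for which there is a slow function $H:M\longrightarrow[0,h]$ with $H=0$ near $A$ and $H=h$ near $A'$. The \emph{Hofer--Zehnder capacity} is $\cHZ(M)\coloneqq\cHZ(M;\{p\},\{p'\})$ for distinct points $p,p'\in M$.
\end{definition}

The last quantity is independent of the points, as Hamiltonian diffeomorphisms act transitively on pairs of distinct points. If $H$ is slow and $0\leq f'\leq1$, then $f\circ H$ is slow. One can therefore flatten a slow function near its extrema at an arbitrarily small cost in oscillation. This shows that Definition \ref{def:capacity} agrees with the definition in \cite{HZ}.

The following is \cite[Theorem 1.10]{Lu} in the case that we need; see also \cite{HV,LT,CC2}.

\begin{theorem}[Hofer--Viterbo, Liu--Tian, Lu]\label{thm:upper}
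If $X_u\cap X^v=\emptyset$, then $\cHZ(\Orb_\lambda;X_u,X^v)\leq m_\lambda(u,v)$.
\end{theorem}

\begin{remark}
Lu's pseudo-capacity involves two further conditions on $H$. It must be constant on neighborhoods of the two cycles that have smooth connected boundaries, and its extreme values must be isolated among its critical values. Small regular neighborhoods of $X_u$ and $X^v$ satisfy the first condition, as these varieties are connected and have real codimension at least two. The second is arranged by flattening $H$ up to regular values near $0$ and $h$. Lu also assumes that the manifold has dimension at least four. On a two-sphere, the bound follows from the coarea formula, since each regular level of a slow function consists of orbits of period greater than one.
\end{remark}

\section{Approximate abelianization}\label{sec:abel}
Throughout this section, $(Z,\Omega)$ is a connected smooth projective variety with a K\"ahler form, and $\T\cong(\C^\times)^k$ acts algebraically on $Z$. We fix a connected smooth closed subvariety $X\subset Z$ of positive dimension. It is not assumed to be $\T$-invariant. In Section \ref{sec:abel-theorem}, we move $X$ so that it becomes almost invariant. In Section \ref{sec:slow}, we deduce that $X$ inherits slow Hamiltonians from $Z$.

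\subsection{The approximate abelianization theorem}\label{sec:abel-theorem}
Write $\zeta_Z$ for the vector field generated by $\zeta\in\Lie(\T)$. A closed set $Z_0\subset Z$ is said to \emph{contain the limit} of a sequence of subsets $X_n\subset Z$ if each neighborhood of $Z_0$ contains $X_n$ for all large $n$.

\begin{definition}
A $\T$-invariant Zariski-closed subset $Z_0\subset Z$ is an \emph{attractor} for $X$ if it contains the limit of $g_nX$ for some sequence $g_n\in\T$.
\end{definition}

\begin{theorem}[Approximate abelianization]\label{thm:abel}
Let $Z_0$ be an attractor for $X$. There are complex submanifolds $X_n\subset Z$ and symplectomorphisms $\psi_n:(X,\Omega|_X)\longrightarrow(X_n,\Omega|_{X_n})$ with the following properties:
\begin{enumerate}[(i)]
\item $Z_0$ contains the limit of $X_n$;
\item $\psi_n(x)=x$ for every point $x\in X$ that is fixed by $\T$;
\item for each $\zeta\in\Lie(\T)$, we have $\displaystyle\lim_{n\to\infty}\ \sup_{z\in X_n}\dist\bigl(\zeta_Z(z),T_zX_n\bigr)=0$.
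\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $X\neq Z$. Let $\pi:\PP(T^*Z)\longrightarrow Z$ be the bundle of lines in $T^*Z$. It carries the contact form $\vartheta$, a holomorphic one-form with values in a line bundle. At a line $[\eta]$, this form is given by $\eta\circ\mathrm d\pi$. The projectivized conormal bundle $\Lambda\subset\PP(T^*Z)$ of $X$ has dimension $m\coloneqq\dim Z-1\geq1$, and $\vartheta$ vanishes on it. For $g\in\T$, the translate $g\Lambda$ is the projectivized conormal bundle of $gX$.

Let $\mathcal K$ be the closure of the orbit $\T\cdot\Lambda$ in the Chow variety of $m$-cycles on $\PP(T^*Z)$. This is a projective variety on which $\T$ acts algebraically, and the orbit is dense in it for the classical topology. Convergence in $\mathcal K$ implies weak convergence of the currents of integration and Hausdorff convergence of the supports \cite{Chi}. The cycles in $\mathcal K$ that are supported in $\pi^{-1}(Z_0)$ form an invariant Zariski-closed subset. This subset is non-empty, as $Z_0$ is an attractor and $\mathcal K$ is compact. By the Borel fixed point theorem, it contains a $\T$-fixed cycle $\Lambda_\infty$. Choose $g_n\in\T$ with $g_n\Lambda\to\Lambda_\infty$, and set $X_n\coloneqq g_nX$. Property (i) follows from the convergence of supports.

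We claim that $\vartheta$ vanishes on the regular locus of each component of $\Lambda_\infty$. Choose a K\"ahler form $\kappa$ on $\PP(T^*Z)$ and a Hermitian metric on the line bundle in which $\vartheta$ takes values. The smooth form
\[
i\,\vartheta\wedge\overline\vartheta\wedge\kappa^{m-1}
\]
has integral zero over each $g_n\Lambda$, and hence over $\Lambda_\infty$. Its restriction to an $m$-dimensional complex submanifold is non-negative, and is zero exactly where the restriction of $\vartheta$ is zero. This proves the claim.

As $\T$ is connected, it preserves each component of $\Lambda_\infty$. The vector field generated by $\zeta$ on $\PP(T^*Z)$ is therefore tangent to the regular locus of each component. By the claim, the continuous function
\[
[\eta]\longmapsto|\eta(\zeta_Z)|/|\eta|
\]
vanishes on the support of $\Lambda_\infty$. Its maximum over $g_n\Lambda$ consequently tends to zero. Up to a fixed normalization, its maximum over the lines conormal to $X_n$ at $z$ is $\dist(\zeta_Z(z),T_zX_n)$. This proves (iii).

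It remains to construct $\psi_n$. Write $g_n=\exp(\xi)$, and consider the K\"ahler forms $\omega_s\coloneqq(\exp(s\xi)^*\Omega)|_X$ for $s\in[0,1]$. Cartan's formula gives
\[
\frac{\mathrm d}{\mathrm ds}\omega_s=\mathrm d\alpha_s,\qquad\text{where}\quad
\alpha_s\coloneqq\bigl(\exp(s\xi)^*\,\Omega(\xi_Z,-)\bigr)\big|_X .
\]
The form $\alpha_s$ vanishes at the points of $X$ fixed by $\T$. Moser's argument thus yields a diffeomorphism $\phi$ of $X$ that fixes these points and satisfies $\phi^*\omega_1=\omega_0$. The map $\psi_n\coloneqq g_n\circ\phi$ is a symplectomorphism satisfying (ii).
\end{proof}

\subsection{Slow Hamiltonians}\label{sec:slow}
A circle acts \emph{semifreely} on a set if every point is either fixed or has trivial stabilizer. The next result only requires this to hold on an attractor.

\begin{proposition}\label{prop:slow}
Let $Z_0$ be an attractor for $X$. Suppose that a circle $\R/\Z\subset\T$ acts on $Z$ in a Hamiltonian fashion with moment map $\mu:Z\longrightarrow[0,h]$, where $h>0$, and that it acts semifreely on $Z_0$. Let $A,A'\subset X$ be non-empty closed sets of $\T$-fixed points with $\mu|_A=0$ and $\mu|_{A'}=h$. Then
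\[
\cHZ(X;A,A')\geq h .
\]
\end{proposition}
\begin{proof}
Let $\zeta_Z$ be the Hamiltonian vector field of $\mu$, and take $X_n$ and $\psi_n$ from Theorem \ref{thm:abel}. The symplectic complement of a complex subspace is its orthogonal complement. The Hamiltonian vector field $Y_n$ of $\mu|_{X_n}$ is therefore the orthogonal projection of $\zeta_Z$ onto $TX_n$. Theorem \ref{thm:abel}(iii) gives
\begin{equation}\label{eq:close}
\sup_{X_n}|Y_n-\zeta_Z|\longrightarrow0 .
\end{equation}

The function $\mu$ has finitely many critical values on $Z$, including $0$ and $h$. Fix $\epsilon\in(0,\frac12)$. Choose a smooth function $f:\R\longrightarrow\R$ such that
\[
f(0)=0,\qquad f(h)\geq(1-2\epsilon)h,\qquad 0\leq f'\leq1-\epsilon,
\]
and such that the support $S$ of $f'$ is a compact subset of $(0,h)$ containing no critical value of $\mu$. Set $H_n\coloneqq f\circ\mu\circ\psi_n$. By Theorem \ref{thm:abel}(ii), this function equals $0$ near $A$ and $f(h)$ near $A'$. It suffices to prove that $H_n$ is slow for some $n$.

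Assume otherwise. Each $Y_n$ then has a closed orbit $\gamma_n$ with $\mu(\gamma_n)\in S$ and period $\tau_n\in(0,1-\epsilon]$. After passing to a subsequence, we have $\tau_n\to\tau$ and $\gamma_n(0)\to z$. Theorem \ref{thm:abel}(i) gives $z\in Z_0$. Since $\mu(z)\in S$, the point $z$ is not fixed by the circle. It therefore has trivial stabilizer.

By \eqref{eq:close} and Gr\"onwall's inequality, $\gamma_n$ converges uniformly on $[0,1]$ to the trajectory of $\zeta_Z$ through $z$. That trajectory thus returns to $z$ at time $\tau\leq1-\epsilon$, which forces $\tau=0$. Now choose a smooth function $\rho$ with $\mathrm d\rho(\zeta_Z)>0$ at $z$. For large $n$, the closed orbit $\gamma_n$ stays in a small neighborhood of $z$, and $\mathrm d\rho(Y_n)>0$ along it by \eqref{eq:close}. This is impossible.
\end{proof}

\section{Degenerations to chains}\label{sec:chains}
We now construct attractors on which a circle acts semifreely. Section \ref{sec:gradings} introduces a condition on gradings that produces them. Section \ref{sec:criterion} states the resulting lower bound on capacities.

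\subsection{{\L}ojasiewicz gradings}\label{sec:gradings}
Let $V=V_0\oplus\cdots\oplus V_\delta$ be an orthogonal decomposition of a Hermitian vector space. For a unit vector $y\in V$, put
\[
J_j([y])\coloneqq|y_0+\cdots+y_j|.
\]
We have $J_0\leq\cdots\leq J_\delta=1$.

\begin{definition}\label{def:grading}
The decomposition is a \emph{{\L}ojasiewicz grading} of \emph{length} $\delta$ for a subset $Y\subset\PP(V)$ if there are constants $C>0$ and $\theta\in(0,1)$ such that
\begin{equation}\label{eq:loj}
J_j^{\,\theta}\leq C\,J_{j+1}\quad\text{on }Y\text{, for all }0\leq j<\delta .
\end{equation}
The associated \emph{chain} is
\[
\mathcal C\coloneqq\bigcup_{0\leq j<\delta}\PP(V_j\oplus V_{j+1})
\]
if $\delta\geq1$, and $\mathcal C\coloneqq\PP(V)$ if $\delta=0$.
\end{definition}

The torus $(\C^\times)^{\delta+1}$ acts on $V$ by scaling the summands, and it preserves $\mathcal C$. The circle generated by \eqref{eq:moment} acts semifreely on $\mathcal C$, as the two weights on each member of the chain differ by one.

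\begin{lemma}\label{lem:chain}
Suppose that we are given a {\L}ojasiewicz grading for $Y\subset\PP(V)$. Choose a real number $R>1/(1-\theta)$. For $s\in(0,1)$, let $g_s$ act on $V_j$ as multiplication by $s^{R^j}$. Then $\mathcal C$ contains the limit of $g_{s_n}Y$ for every sequence $s_n\to0$.
\end{lemma}
\begin{proof}
Assume otherwise. After passing to a subsequence, there are points $[y]\in Y$, depending on $n$, such that $[g_sy]$ converges to a point outside $\mathcal C$. Here $s=s_n$ and $|y|=1$. The limit has non-zero components in $V_a$ and $V_b$ for some indices with $b\geq a+2$. Put $r\coloneqq|g_sy|$. There is then a constant $c>0$ such that
\[
s^{R^a}|y_a|\geq c\,r\qquad\text{and}\qquad s^{R^b}|y_b|\geq c\,r
\]
for large $n$. We also have $s^{R^j}|y_j|\leq r$ for every $j$. It follows that
\[
J_a([y])\geq c\,s^{-R^a}r,\qquad J_{a+1}([y])\leq(a+2)\,s^{-R^{a+1}}r,\qquad\text{and}\qquad r\leq c^{-1}s^{R^b}.
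\]
Substituting the first two estimates into \eqref{eq:loj} and then using the third gives
\[
s^{R^{a+1}-\theta R^a}\leq C'\,r^{1-\theta}\leq C''\,s^{(1-\theta)R^b},
\]
with constants independent of $n$. On the other hand,
\[
(1-\theta)R^b\geq(1-\theta)R^{a+2}>R^{a+1}>R^{a+1}-\theta R^a.
\]
This is a contradiction as $s\to0$.
\end{proof}

\subsection{A lower bound for projective manifolds}\label{sec:criterion}
The following criterion makes no assumption of homogeneity.

\begin{theorem}\label{thm:criterion}
Let $X$ be a connected projective manifold. Suppose that $\iota_i:X\longrightarrow\PP(V^{(i)})$, $i\in I$, are finitely many holomorphic maps whose product is an embedding. Equip $X$ with the form $\sum_{i\in I}a_i\iota_i^*\FS$, where the $a_i$ are positive real numbers. For each $i$, let
\[
V^{(i)}=V^{(i)}_0\oplus\cdots\oplus V^{(i)}_{\delta_i}
\]
be a {\L}ojasiewicz grading for $\iota_i(X)$. If $A,A'\subset X$ are disjoint non-empty closed sets with $\iota_i(A)\subset\PP(V_0^{(i)})$ and $\iota_i(A')\subset\PP(V^{(i)}_{\delta_i})$ for all $i$, then
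\[
\cHZ(X;A,A')\geq\sum_{i\in I}a_i\delta_i .
\]
\end{theorem}
\begin{proof}
Put $h\coloneqq\sum_ia_i\delta_i$, which we may assume to be positive. Regard $X$ as a subvariety of $Z\coloneqq\prod_i\PP(V^{(i)})$, and let $\Omega$ be the sum of the forms $a_i\FS$ on the factors. Let $\T$ be the product of the tori that scale the summands $V^{(i)}_j$. Applying Lemma \ref{lem:chain} in each factor shows that the product $Z_0\coloneqq\prod_i\mathcal C_i$ of the chains is an attractor for $X$.

Consider the circle in $\T$ that acts with weight $j$ on every $V_j^{(i)}$. Its moment map is $\mu=\sum_ia_i\mu_i$, where $\mu_i$ is the function \eqref{eq:moment} on the $i$th factor. The circle acts semifreely on each $\mathcal C_i$, and hence on $Z_0$. The function $\mu$ takes values in $[0,h]$. The sets $A$ and $A'$ consist of $\T$-fixed points, on which $\mu$ equals $0$ and $h$, respectively. Proposition \ref{prop:slow} now gives the result.
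\end{proof}

\begin{example}
Let $X\subset\PP(V)$ be a connected complex submanifold that is not a linear subspace. Then $\cHZ(X,\FS|_X)\geq2$. To see this, fix $p'\in X$. Choose a linear form $\ell$ that vanishes on the embedded tangent space at $p'$ but not on $X$, and a point $p\in X$ at which $\ell\neq0$. By Moser's theorem, we may change the inner product so that the line $p$ is orthogonal to $\ker\ell$. Let $V_0=p$, let $V_2=p'$, and let $V_1$ be the orthogonal complement of $V_0\oplus V_2$. On $X$, the function $J_1$ is comparable to the distance from $p'$, while $J_0$ is bounded by a multiple of the square of that distance. Condition \eqref{eq:loj} therefore holds with $\theta=\frac12$.
\end{example}

\section{The capacity theorem}\label{sec:capacity}
We return to the notation of Section \ref{sec:orbits}, and fix $u,v\in W$. Section \ref{sec:demazure} associates to this pair a {\L}ojasiewicz grading of each fundamental representation. Section \ref{sec:curves} realizes the lengths of these gradings as the degrees of a single rational curve. We prove part (ii) of the main theorem in Section \ref{sec:proof}.

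\subsection{Gradings from Demazure modules}\label{sec:demazure}
Fix a fundamental weight $\varpi_i$. Consider the Demazure module and opposite Demazure module
\[
D_u\coloneqq\operatorname{span}(B\cdot ue_i)\qquad\text{and}\qquad D^v\coloneqq\operatorname{span}(B^-\cdot ve_i)
\]
in $V^{(i)}$. For $i\in I$, we have $\iota_i(X_u)\subset\PP(D_u)$ and $\iota_i(X^v)\subset\PP(D^v)$. Let $U_j$ be the span of all products of at most $j$ elements of $\g_\C$ in the enveloping algebra, and put
\[
F_j\coloneqq U_j\cdot D_u\quad\text{for }j\geq0,\qquad F_{-1}\coloneqq0 .
\]
As $V^{(i)}$ is irreducible, $F_j=V^{(i)}$ for large $j$. We may therefore define
\begin{equation}\label{eq:delta}
\delta_i(u,v)\coloneqq\min\{j\geq0\mid F_j\text{ is not orthogonal to }D^v\}.
\end{equation}
Write $\delta=\delta_i(u,v)$, and set
\begin{equation}\label{eq:grading}
V^{(i)}_j\coloneqq F_j\cap F_{j-1}^\perp\quad\text{for }0\leq j<\delta,\qquad V^{(i)}_\delta\coloneqq F_{\delta-1}^\perp .
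\end{equation}
This is an orthogonal decomposition of $V^{(i)}$ with $D_u\subset V_0^{(i)}$ and $D^v\subset V^{(i)}_\delta$.

\begin{proposition}\label{prop:loj}
The decomposition \eqref{eq:grading} is a {\L}ojasiewicz grading for the orbit $G\cdot[e_i]\subset\PP(V^{(i)})$.
\end{proposition}
\begin{proof}
Condition \eqref{eq:loj} is trivial for $j=\delta-1$, so let $j\leq\delta-2$. Then $J_j$ and $J_{j+1}$ are the norms of the projections onto $F_j$ and $F_{j+1}$. For a unit vector $y\in F_j$, consider the holomorphic function
\[
\varphi_y:G_\C\longrightarrow\C,\qquad g\longmapsto(ge_i,y).
\]
Its derivative along the right-invariant vector field of $\xi\in\g_\C$ is
\[
(\xi ge_i,y)=(ge_i,\xi^\dagger y),
\]
where $\xi^\dagger\in\g_\C$ is the adjoint of $\xi$. Since $\xi^\dagger y\in F_{j+1}$, we obtain
\[
|(\mathrm d\varphi_y)_g|\leq C_1\,J_{j+1}([ge_i])\qquad\text{for all }g\in G .
\]

The {\L}ojasiewicz gradient inequality \cite{Loj} states that a holomorphic function $\varphi$ satisfies $|\varphi|^\theta\leq C|\mathrm d\varphi|$ near each of its zeros, for some $C>0$ and $\theta\in(0,1)$. Near a point of $G$ at which $\varphi_y\neq0$, we instead have $J_{j+1}\geq|\varphi_y|$ bounded away from zero. As $G$ is compact and $|\varphi_y|\leq1$ on $G$, there are $C_2>0$ and $\theta\in(0,1)$ such that
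\[
|\varphi_y(g)|^\theta\leq C_2\,J_{j+1}([ge_i])\qquad\text{for all }g\in G .
\]
Letting $y$ range over an orthonormal basis of $F_j$ gives \eqref{eq:loj} for this $j$. We finish by taking the largest of the finitely many exponents $\theta$ that arise.
\end{proof}

\subsection{Rational curves of the same degrees}\label{sec:curves}
For each fundamental weight, consider the generalized minor
\[
\Delta_i:G_\C\longrightarrow\C,\qquad g\longmapsto(g\,ue_i,\,ve_i).
\]

\begin{lemma}\label{lem:order}
The integer $\delta_i(u,v)$ is the minimum, over all $b\in B$, of the order of vanishing of $\Delta_i$ at $b$.
\end{lemma}
\begin{proof}
For $b_1,b_2\in B$, the order of $\Delta_i$ at $b_1b_2$ is the order of $g\longmapsto\Delta_i(b_1gb_2)$ at the identity. The derivatives of order at most $j$ of the latter function at the identity are the numbers
\[
(E\,b_2ue_i,\ b_1^\dagger ve_i),\qquad E\in U_j .
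\]
The vectors $b_2ue_i$ span $D_u$. Since $B^\dagger=B^-$, the vectors $b_1^\dagger ve_i$ span $D^v$. All of these derivatives vanish, for all $b_1$ and $b_2$, precisely when $F_j$ is orthogonal to $D^v$.
\end{proof}

\begin{proposition}\label{prop:curve}
There is a morphism $\PP^1\longrightarrow\Orb_\lambda$ of degree $(\delta_i(u,v))_{i\in I}$ whose image meets both $X_u$ and $X^v$.
\end{proposition}
\begin{proof}
Write $\delta_i=\delta_i(u,v)$. By Lemma \ref{lem:order}, the function $t\longmapsto\Delta_i(b\exp(t\xi))$ vanishes to order exactly $\delta_i$ at $t=0$ for $(b,\xi)$ in a non-empty Zariski-open subset of $B\times\g_\C$. Choose one pair $(b,\xi)$ that works for all fundamental weights, and put
\[
g(t)\coloneqq b\exp(t\xi)\,u\in G_\C(\C[[t]]).
\]
The principal minors of $v^{-1}g(t)$ are the non-zero series $\Delta_i(b\exp(t\xi))$. This element therefore has a Gauss decomposition over $\C((t))$. Setting $N_v\coloneqq vN^-v^{-1}$, we can write
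\[
g(t)=n(t)\,v\,\tau(t)\,n_+(t),
\]
where $n$, $\tau$, and $n_+$ are $\C((t))$-points of $N_v$, $T_\C$, and $N$, respectively. The series $\varpi_i(\tau(t))$ has order $\delta_i$.

We have $\C((t))=\C[[t]]\oplus t^{-1}\C[t^{-1}]$. Induction along a central series of the unipotent group $N_v$ gives a factorization
\[
n(t)=n_0(t)\,n_1(t),\qquad n_0\in N_v(\C[[t]]),\quad n_1\in N_v(\C[t^{-1}]),\quad n_1(\infty)=1 .
\]
The map $t\longmapsto n_1(t)vP$ is defined on $\PP^1\setminus\{0\}$, and extends to a morphism $\gamma:\PP^1\longrightarrow G_\C/P$. We have $\gamma(\infty)=vP$. Over $\C((t))$, we also have $\gamma(t)=n_0(t)^{-1}g(t)P$. It follows that $\gamma(0)=n_0(0)^{-1}buP$.

We next compute the degree. The map $\iota_i\circ\gamma$ is represented by the vector-valued function
\[
n_1(t)\,ve_i=\varpi_i(\tau(t))^{-1}\,n_0(t)^{-1}g(t)\,e_i .
\]
The left-hand side is regular and nowhere zero on $\PP^1\setminus\{0\}$. The right-hand side has a pole of order exactly $\delta_i$ at $0$, because $n_0(t)^{-1}g(t)e_i$ is regular and non-zero there. We conclude that $\iota_i\circ\gamma$ has degree $\delta_i$.

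Finally, $N_v=(N_v\cap N)(N_v\cap N^-)$. Write $n_0(0)=n'n''$ with $n'\in N$ and $n''\in N^-$. The translate $n''\gamma$ has the same degree as $\gamma$, and satisfies
\[
n''\gamma(0)=(n')^{-1}buP\in X_u\qquad\text{and}\qquad n''\gamma(\infty)=n''vP\in X^v .\qedhere
\]
\end{proof}

\subsection{Proof of the capacity theorem}\label{sec:proof}
The following is part (ii) of the main theorem, together with a representation-theoretic formula for both of its sides.

\begin{theorem}\label{thm:main}
If $X_u\cap X^v=\emptyset$, then
\[
\cHZ(\Orb_\lambda;X_u,X^v)=m_\lambda(u,v)=\sum_{i\in I}a_i\,\delta_i(u,v).
\]
\end{theorem}
\begin{proof}
We verify each inequality in the sequence
\[
\sum_{i\in I}a_i\,\delta_i(u,v)\ \leq\ \cHZ(\Orb_\lambda;X_u,X^v)\ \leq\ m_\lambda(u,v)\ \leq\ \sum_{i\in I}a_i\,\delta_i(u,v).
\]
By \eqref{eq:kks} and Proposition \ref{prop:loj}, Theorem \ref{thm:criterion} applies to the gradings \eqref{eq:grading}, with $A=X_u$ and $A'=X^v$. This gives the first inequality. The second is Theorem \ref{thm:upper}. The third follows from Proposition \ref{prop:curve} and Theorem \ref{thm:FW}.
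\end{proof}

\section{Explicit formulas and the Gromov width}
Section \ref{sec:explicit} deduces part (i) of the main theorem, and Section \ref{sec:table} lists its values. Section \ref{sec:width} proves part (iii).

\subsection{The Hofer--Zehnder capacity}\label{sec:explicit}
For $u=1$ and $v=w_0$, the two Schubert varieties are distinct points. The integer $\delta_i(1,w_0)$ is then the PBW degree of a lowest weight vector in $V^{(i)}$. These degrees are known \cite{BBDF}. We include a uniform computation, based on the method of \cite{Jos,Kos}.

\begin{lemma}\label{lem:pbw}
We have $\delta_i(1,w_0)=\sum_{\beta\in\mathcal B}\langle\varpi_i,\beta^\vee\rangle$.
\end{lemma}
\begin{proof}
In this case $D_u=\C e_i$ and $D^v=\C w_0e_i$. The space $U_j$ is stable under taking adjoints, so $\delta_i(1,w_0)$ is the order of vanishing at the identity of
\[
\varphi(g)\coloneqq(g\,w_0e_i,\ e_i).
\]
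For $b\in B^-$, we have $\varphi(gb)=(w_0\varpi_i)(b)\,\varphi(g)$ and $\varphi(bg)=\varpi_i(b)\,\varphi(g)$. Let $\varphi_0$ be the lowest-order non-zero term in the Taylor series of $\varphi\circ\exp$. The first identity shows that $\varphi_0$ descends to $\g_\C/\mathfrak b^-$. The two identities together give
\[
\varphi_0(\Ad_b\xi)=(\varpi_i-w_0\varpi_i)(b)\,\varphi_0(\xi)\qquad\text{for all }b\in B^- .
\]
In particular, $\varphi_0$ has no zeros on the open $B^-$-orbit.

By Theorem \ref{thm:cascade}, the restriction of $\varphi_0$ to $\bigoplus_{\beta\in\mathcal B}\g_\beta$ is non-zero. Let $\prod_\beta x_\beta^{r_\beta}$ be a monomial occurring in this restriction, where $x_\beta$ is a coordinate on $\g_\beta$. Comparing weights and using Theorem \ref{thm:cascade} again, we find that
\[
\sum_{\beta\in\mathcal B}r_\beta\,\beta=\varpi_i-w_0\varpi_i=\sum_{\beta\in\mathcal B}\langle\varpi_i,\beta^\vee\rangle\,\beta .
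\]
The roots in $\mathcal B$ are linearly independent, so $r_\beta=\langle\varpi_i,\beta^\vee\rangle$. The degree of the homogeneous polynomial $\varphi_0$ is $\sum_\beta r_\beta$.
\end{proof}

Combining Lemma \ref{lem:pbw} with Theorem \ref{thm:main} yields the following.

\begin{corollary}\label{cor:HZ}
For every non-zero dominant $\lambda$, we have $\cHZ(\Orb_\lambda)=\sum_{\beta\in\mathcal B}\langle\lambda,\beta^\vee\rangle$.
\end{corollary}

\subsection{Values in each Lie type}\label{sec:table}
For the classical groups, write $\lambda=(\lambda_1,\dots,\lambda_n)$ in the standard coordinates. For the exceptional groups, write $\lambda=\sum a_i\varpi_i$ with $a_i\geq0$ and Bourbaki's numbering. Corollary \ref{cor:HZ} gives the following values, and shows that the capacity is additive over the simple factors of $G$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l}
G & \cHZ(\Orb_\lambda)\\ \hline
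\operatorname{U}(n) & \sum_{k\leq n/2}(\lambda_k-\lambda_{n+1-k})\\
\operatorname{Sp}(n) & \lambda_1+\cdots+\lambda_n\\
\operatorname{SO}(2n+1) & 2\sum_{k\text{ odd},\ k\leq n}\lambda_k\\
\operatorname{SO}(2n) & 2\sum_{k\text{ odd},\ k<n}\lambda_k\\
G_2 & 2a_1+2a_2\\
F_4 & 2a_1+6a_2+4a_3+2a_4\\
E_6 & 2a_1+2a_2+4a_3+6a_4+4a_5+2a_6\\
E_7 & 2a_1+5a_2+6a_3+8a_4+7a_5+4a_6+3a_7\\
E_8 & 4a_1+8a_2+10a_3+14a_4+12a_5+8a_6+6a_7+2a_8
\end{array}
\]

\begin{example}\label{ex:og}
Take $G=\operatorname{SO}(9)$ and $\lambda=(1,1,1,0)$. This is a non-regular orbit, namely the Grassmannian of isotropic three-planes in $\C^9$. Its Hofer--Zehnder capacity is $4$. On the other hand, consider the linear Hamiltonian associated to a dominant element $\xi=(\xi_1,\dots,\xi_4)$ of the Cartan subalgebra. Its oscillation is $2(\xi_1+\xi_2+\xi_3)$, and it rotates a root sphere with frequency $\xi_1+\xi_2$. If it is slow, then $\xi_1+\xi_2<1$, and its oscillation is less than $3$. The Hamiltonians that approach the capacity therefore do not come from one-parameter subgroups of $G$.
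\end{example}

\subsection{The Gromov width}\label{sec:width}
A ball of radius $r$ has capacity $\pi r^2$. We use the following form of the McDuff--Polterovich criterion \cite[Corollary 2.1.D]{MP}; see also \cite{EV}.

\begin{theorem}[McDuff--Polterovich]\label{thm:MP}
Let $(X,\omega)$ be a closed K\"ahler manifold, and let $\sigma:\widetilde X\longrightarrow X$ be its blow-up at a point, with exceptional divisor $E$. If the class $\sigma^*[\omega]-t[E]$ is K\"ahler for some $t>0$, then a ball of capacity $t$ embeds symplectically into $(X,\omega)$.
\end{theorem}

\begin{proposition}
We have $w(\Orb_\lambda)=\min_{i\in I}a_i$. This is the smallest positive number of the form $\langle\lambda,\alpha^\vee\rangle$, where $\alpha$ is a root.
\end{proposition}
\begin{proof}
Put $a\coloneqq\min_{i\in I}a_i$. The second assertion holds because every positive coroot is a non-negative integral combination of simple coroots. The inequality $w(\Orb_\lambda)\leq a$ is proved in \cite{CC1}. The reverse inequality is immediate for a two-sphere, so assume that $\dim_\C\Orb_\lambda\geq2$.

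Let $\ell_i\coloneqq[\iota_i^*\FS]$. The class $\sum_{i\in I}\ell_i$ is very ample. Hyperplanes through the blown-up point therefore show that $\sigma^*(\sum_{i}\ell_i)-[E]$ is base-point free, and hence nef. It follows that
\[
\sigma^*[\omega_\lambda]-a[E]=a\Bigl(\sigma^*\sum_{i\in I}\ell_i-[E]\Bigr)+\sum_{i\in I}(a_i-a)\,\sigma^*\ell_i
\]
is nef. The class $\sigma^*[\omega_\lambda]-t[E]$ is K\"ahler for all sufficiently small $t>0$, and the sum of a K\"ahler class and a nef class is K\"ahler. Taking convex combinations shows that it is K\"ahler for all $t\in(0,a)$. Theorem \ref{thm:MP} now gives $w(\Orb_\lambda)\geq a$.
\end{proof}

\end{document}
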